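\documentclass[11pt,reqno,oneside]{amsart}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Local solvability for semilinear equations]{Local Solvability for Semilinear Equations with and without Condition (P)}
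\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Egorov's problem of finding necessary conditions for the local solvability of non-linear partial differential equations. For an arbitrary nowhere vanishing smooth complex vector field $L$ and a smooth function $F$ on $\C$, we prove that $Lu+F(u)=f$ is locally solvable for all smooth $f$ if and only if $L$ satisfies the Nirenberg--Treves condition (P) or $F$ is not holomorphic. Thus Lewy's equation becomes solvable when $|u|^2u$ is added to it, but not when $u^3$ is added. The existence result extends to operators of principal type of any order. We also show that, from order two on, neither (P) nor H\"ormander's bracket condition is necessary in general, even for holomorphic non-linearities: there is a second order operator $P$ of principal type such that $Pu+F(u)=f$, with $F$ entire, is locally solvable exactly when $F$ is not affine.
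\end{abstract}

\subjclass[2020]{Primary 35A01, 35F20, 35G20}
\keywords{Local solvability, condition (P), Lewy operator, Gaussian beam, non-linear wave interaction}
\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^n$ be open, $n\ge2$, and let $P$ be a differential operator of order $m\ge1$ on $\Omega$ with smooth complex coefficients and principal symbol $p$. We assume that $P$ is of principal type, in the sense that $\p_\xi p(x,\xi)\ne0$ for all $\xi\in\R^n\setminus0$. Write $D=-i\p$ and $Ju=(D^\alpha u)_{|\alpha|\le m-1}\in\C^d$. We consider the semilinear equation
\begin{equation}\label{main}
Pu+F(x,Ju)=f,
\end{equation}
where $u$ is complex valued and $F:\Omega\times\C^d\to\C$ is smooth in the real sense.

\begin{definition}
Equation \eqref{main} is \emph{locally solvable} at $x_0\in\Omega$ if, for every $f\in C^\infty(\Omega)$ and every integer $k\ge m$, it has a $C^k$ solution in some neighbourhood of $x_0$. The neighbourhood may depend on $f$ and $k$.
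\end{definition}

For linear equations, local solvability is equivalent to condition (P) near $x_0$. This condition says that there is no smooth function $q$ on $T^*\Omega\setminus0$ such that $\im(qp)$ takes both signs on a null bicharacteristic of $\re(qp)$ along which $q\neq0$. It implies H\"ormander's condition
\begin{equation}\label{bracket}
\{\re p,\im p\}=0\quad\text{where }p=0.
\end{equation}
Egorov asked for necessary conditions of this kind for non-linear equations, see \cite[Section 1]{Po}. Our first result gives a necessary and sufficient condition for semilinear equations of first order.

\begin{theorem}\label{th:first}
Let $L$ be a nowhere vanishing smooth complex vector field on $\Omega$ and let $F\in C^\infty(\C)$. The equation $Lu+F(u)=f$ is locally solvable at $x_0$ if and only if $F$ is not holomorphic on $\C$ or $L$ satisfies \textup{(P)} in a neighbourhood of $x_0$.
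\end{theorem}

No analyticity, finite type or integrability assumption is made on $L$. For example, let $L=\p_1+i\p_2-2i(x_1+ix_2)\p_3$ be Lewy's operator. Then $Lu+|u|^2u=f$ is locally solvable at every point of $\R^3$, while $Lu+u^3=f$ is locally solvable at no point.

Theorem \ref{th:first} follows from the linear theory under (P) and the next two results. The first one holds for operators of any order.

\begin{theorem}\label{th:suff}
Suppose that there is $z\in\C^d$ such that
\begin{equation}\label{anti}
\sum_{|\alpha|=m-1}\frac{\p F}{\p\bar z_\alpha}(x_0,z)\,\xi^\alpha\neq0\quad\text{whenever }\xi\in\R^n\setminus0\text{ and }p(x_0,\xi)=0.
\end{equation}
Then \eqref{main} is locally solvable at $x_0$.
\end{theorem}

For $m=1$, condition \eqref{anti} holds as soon as $F(x_0,\cdot)$ is not holomorphic. For odd $m$, the theorem shows that $Pu+|\Delta^{(m-1)/2}u|^2=f$ is locally solvable for every $P$ of principal type.

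\begin{theorem}\label{th:nec}
Let $L$ be a nowhere vanishing smooth complex vector field for which \textup{(P)} fails in every neighbourhood of $x_0$. Let $F\in C^\infty(\Omega\times\C)$ be holomorphic in its last variable. Then the set of those $f\in C^\infty(\Omega)$ for which $Lu+F(x,u)=f$ has a bounded weak solution in some neighbourhood of $x_0$ is meagre.
\end{theorem}

One might expect Theorem \ref{th:nec} to extend to higher order operators. Indeed, if $F$ is holomorphic and (P) fails, then every linearization of \eqref{main} at a smooth function is a non-solvable linear equation. Our last result shows that this expectation is false. Let $(t,x,y)$ be the coordinates of $\R^3$ and set
\begin{equation}\label{model}
P=\p_t(\p_x+i\p_y)+it\p_x^2.
\end{equation}
Here $-p=\tau(\xi+i\eta)+it\xi^2$, so $P$ is of principal type. At $t=0$, $(\tau,\xi,\eta)=(0,1,0)$ we have $p=0$ and $\{\re p,\im p\}=1$. Hence both \eqref{bracket} and (P) fail at the origin.

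\begin{theorem}\label{th:second}
Let $P$ be given by \eqref{model} and let $F$ be an entire function. The equation $Pu+F(u)=f$ has a $C^\infty$ solution near the origin for every $f\in C^\infty(\R^3)$ if and only if $F$ is not affine.
\end{theorem}

Let us describe the ideas of the proofs. Theorem \ref{th:suff} rests on testing the equation with a bilinear, rather than Hermitian, pairing. In the simplest case the identity is
\[
\int(Lv+\beta\bar v)\,v\,dx=\int\beta|v|^2\,dx-\frac12\int(\dv L)\,v^2\,dx,\qquad v\in C_c^\infty,
\]
and no derivative of $v$ is left on the right. For Theorem \ref{th:nec} we use Gaussian beams whose amplitudes depend holomorphically on the unknown. This removes the non-linear term without any smallness or regularity of the solution. For Theorem \ref{th:second} we insert into the solution a lacunary series of waves that solve $Pg=0$. Their quadratic interaction with a second family of waves produces exactly the part of $f$ that is missing from the range of $P$.

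We do not characterize local solvability for $m\ge2$, and we do not know whether the neighbourhood in Theorem \ref{th:suff} can always be chosen independently of $k$.

\subsection{Earlier studies and related results}
The first linear equation without local solutions was found by Lewy \cite{Le}, and H\"ormander \cite{Ho60} proved that \eqref{bracket} is necessary. Nirenberg and Treves \cite{NT63,NT70} introduced condition (P). For smooth coefficients, its sufficiency is due to Beals and Fefferman \cite{BF}, and its necessity to Moyer and H\"ormander, see \cite[Section 26.4]{Ho85}. The pseudodifferential case was completed by Dencker \cite{De06}. We refer to \cite[Chapter IV]{BCH} for vector fields.

Local existence theorems for semilinear equations whose linear part satisfies (P) are due to Dehman \cite{Deh} and to Hounie and Santiago \cite{HS}. That case of Theorem \ref{th:first} is therefore not new. Dencker \cite{De24} treats quasilinear operators of real principal type. In the opposite direction, Popivanov \cite{Po} records Egorov's problem and gives examples of non-linear equations without classical solutions, or without solutions in $L^\infty\cap H^s$, $s>0$. The related instability of non-linear Cauchy problems is studied in \cite{LMX}. We are not aware of an earlier proof that (P) is necessary for general vector fields with a holomorphic non-linearity, nor of an earlier equation of principal type that is made solvable by such a non-linearity.

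The closest antecedent of Theorem \ref{th:suff} is Stein's observation \cite{St} that the non-solvable Kohn Laplacian on the Heisenberg group becomes solvable when a non-zero constant is added. For $m=1$, our estimate amounts to viewing the linearized equation as a symmetric positive system in the sense of Friedrichs \cite{Fr}. Linear equations containing $\bar u$ have been studied on tori, with constant coefficients or under (P), see for instance \cite{KMT}.

In the proof of Theorem \ref{th:nec}, the equations for the phase are those of \cite[Section 26.4]{Ho85}, and the invariance argument is that of Bony and Brezis, see \cite{Br}. Treating the unknown as an extra holomorphic variable goes back at least to \cite{BGT,HT}. The use of high frequency oscillations to cancel an error through a quadratic term originates with Nash \cite{Na}, and the proof of Theorem \ref{th:second} is also related to Coron's return method \cite{Co}.

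The paper is organized as follows. Section \ref{s2} contains the proof of Theorem \ref{th:suff}. Theorems \ref{th:nec} and \ref{th:first} are proved in Section \ref{s3}, and Theorem \ref{th:second} in Section \ref{s4}. Each section has its own notation.

\section{The Non-Holomorphic Case}\label{s2}

In this section we take $x_0=0$ and cut off $f$, $F$ and the coefficients of $P$ in the variable $x$, away from the origin. We write $\norm{\cdot}_s$ for the norm of $H^s(\R^n)$ and $B_r$ for the ball of radius $r$ centred at $0$. Transposes are taken with respect to the bilinear pairing $(v,w)=\int vw\,dx$.

The linearizations of \eqref{main} are real-linear operators of the form
\begin{equation}\label{T}
Tw=Qw+B\bar w.
\end{equation}
Here $Q$ and $B$ are differential operators of orders $m$ and $m-1$, with coefficients in $C_c^\infty(\R^n)$ and principal symbols $p$ and $\beta$.

\begin{proposition}\label{prop:inverse}
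Suppose that
\begin{equation}\label{hyp}
\p_\xi p(0,\xi)\neq0\quad\text{and}\quad|p(0,\xi)|+|\beta(0,\xi)|>0\quad\text{for all }\xi\ne0.
\end{equation}
Then for every $s\in\R$ there are $r>0$ and a bounded real-linear map $S:H^s\to H^{s+m-1}$ such that $TSg=g$ in $B_r$ for all $g\in H^s$.
\end{proposition}

\subsection{An energy estimate}
The proposition follows by duality from the next lemma.

\begin{lemma}\label{lem:energy}
Assume \eqref{hyp}. For every $s\in\R$ there are $r,C>0$ such that
\[
\norm{w}_{s+m-1}\le C\norm{Tw}_s,\qquad w\in C_c^\infty(B_r).
\]
\end{lemma}

\begin{proof}
Set $\sigma=s+m-1$ and let $w\in C_c^\infty(B_r)$, $r\le1$. We denote by $\mathcal R$ any quantity of the form $Cr\norm{w}_\sigma+C_r\norm{w}_{\sigma-1}$, with $C$ independent of $r$. If $E$ is a classical pseudodifferential operator of order $\ell$ whose principal symbol vanishes at $x=0$, then
\begin{equation}\label{small}
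\norm{Ew}_{\sigma-\ell}\le\mathcal R.
\end{equation}
Indeed, Taylor's formula gives $Ew=\sum_jE_j(x_jw)+E'w$, with $E_j$ of order $\ell$ and $E'$ of order $\ell-1$. We may replace $x_j$ by a function in $C_c^\infty$ bounded by $2r$, and the commutator of this function with $\jap{D}^\sigma$ has order $\sigma-1$.

\smallskip
\textbf{Step 1.} We construct a multiplier. We use the Weyl calculus, in which transposition replaces a symbol $a(x,\xi)$ by $a(x,-\xi)$. Let $q$ be the part of degree $m-1$ of the Weyl symbol of $Q$. Define
\[
\mu_0(\xi)=\overline{\beta(0,-\xi)}\,|\xi|^{2s},\qquad
\mu_1(\xi)=\big(\p_\xi\mu_0\cdot\p_xp+2i\mu_0q\big)\frac{\overline{\p_\xi p}}{|\p_\xi p|^2}\bigg|_{x=0},
\]
and $\mu=\mu_0+x\cdot\mu_1$. This symbol is homogeneous of degree $2s+m-1$, and it satisfies $\mu(x,-\xi)=(-1)^{m-1}\mu(x,\xi)$. With $\{\mu,p\}=\p_\xi\mu\cdot\p_xp-\p_x\mu\cdot\p_\xi p$, the choice of $\mu_1$ gives
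\begin{equation}\label{cancel}
-i\{\mu,p\}+2\mu q=0\quad\text{at }x=0.
\end{equation}
Cut off $\mu$ for large $|x|$, and near $\xi=0$ by an even function. Its Weyl quantization $M$ then satisfies $M^t=(-1)^{m-1}M$.

\smallskip
\textbf{Step 2.} We prove the estimate up to a lower order term. We have
\[
2(Qw,Mw)=\big((M^tQ+Q^tM)w,w\big).
\]
The Weyl symbol of $Q^t$ is $(-1)^{m-1}(-p+q)$ modulo terms of degree $m-2$. Hence $M^tQ+Q^tM$ has order $2\sigma$ and principal symbol $(-1)^{m-1}(-i\{\mu,p\}+2\mu q)$. By \eqref{cancel} and \eqref{small}, $|(Qw,Mw)|\le\mathcal R\norm w_\sigma$.

Next, $(B\bar w,Mw)=(\bar w,B^tMw)$, and the principal symbol of $B^tM$ at $x=0$ is $|\beta(0,\xi)|^2|\xi|^{2s}$. Since $\norm{Mw}_{-s}\le C\norm w_\sigma$, another application of \eqref{small} gives
\[
\norm{\beta(0,D)w}_s^2\le\big(C\norm{Tw}_s+\mathcal R\big)\norm w_\sigma.
\]
It also follows from \eqref{T} and \eqref{small} that $\norm{p(0,D)w}_{s-1}\le\norm{Tw}_s+\mathcal R$. By \eqref{hyp} and homogeneity,
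\[
\norm w_\sigma^2\le C\big(\norm{\beta(0,D)w}_s^2+\norm{p(0,D)w}_{s-1}^2+\norm w_{\sigma-1}^2\big).
\]
Fixing $r$ small enough, we conclude that
\begin{equation}\label{almost}
\norm w_\sigma\le C\big(\norm{Tw}_s+\norm w_{\sigma-1}\big),\qquad w\in C_c^\infty(B_r).
\end{equation}

\smallskip
\textbf{Step 3.} Suppose that the lemma is false. Then there are $w_\nu\in C_c^\infty(B_{1/\nu})$ with $\norm{w_\nu}_\sigma=1$ and $\norm{Tw_\nu}_s\to0$. A subsequence converges in $H^{\sigma-1}$ to some $w$, and $w\neq0$ by \eqref{almost}. Moreover $Tw=0$ and $\supp w=\{0\}$. Thus $\widehat w$ is a polynomial, with leading homogeneous part $w_\ell\ne0$ of some degree $\ell$. The part of degree $\ell+m$ of the polynomial $\widehat{Tw}$ is $p(0,\xi)w_\ell(\xi)$, which is not zero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:inverse}]
The operator $T'w=Q^tw+\overline{B^tw}$ satisfies $\re(Tv,w)=\re(v,T'w)$. It has the form \eqref{T} with symbols $(-1)^mp$ and $\bar\beta$. Lemma \ref{lem:energy} therefore gives $\norm w_{-s}\le C\norm{T'w}_{1-m-s}$ on $C_c^\infty(B_r)$ for some $r>0$. For $g\in H^s$, the real-linear functional $T'w\mapsto\re(g,w)$ is thus well defined and bounded on a real subspace of $H^{1-m-s}$. Extend it by continuity to the closure, and by zero to the orthogonal complement. The extension equals $\re(Sg,\cdot)$ for a unique $Sg\in H^{s+m-1}$, and $S$ is real-linear and bounded. Finally, $\re(TSg-g,w)=0$ for all complex $w\in C_c^\infty(B_r)$.
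\end{proof}

\subsection{Proof of Theorem \ref{th:suff}}\label{s2.2}
Since $p(0,\cdot)\not\equiv0$, we can choose linear coordinates in which $\{x_1=0\}$ is non-characteristic at $0$. Prescribe the derivatives $\p^\alpha u(0)$ with $\alpha_1<m$, in such a way that the $(m-1)$-jet at $0$ is the one given by $z$. The equation determines the other derivatives at $0$, by induction on $|\alpha|$ and then on $\alpha_1$. By Borel's lemma there is $u_0\in C_c^\infty(\R^n)$ with $Ju_0(0)=z$ such that
\[
e=f-Pu_0-F(x,Ju_0)
\]
vanishes to infinite order at $0$.

For $u=u_0+v$ the equation reads $Tv+\mathcal N(v)=e$, where $T$ is the linearization at $u_0$. For every integer $s>n/2$, the remainder $\mathcal N$ is a $C^1$ map from $H^{s+m-1}$ to $H^s$ with $\mathcal N(0)=0$ and $\mathcal N'(0)=0$. The operator $T$ has the form \eqref{T}, and $\beta(0,\xi)$ is $(-1)^{m-1}$ times the sum in \eqref{anti}. So \eqref{hyp} holds. Fix an integer $s>k+n/2$ and take $S$ and $r$ from Proposition \ref{prop:inverse}.

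Let $\chi\in C_c^\infty(\R^n)$ be equal to $1$ on $B_1$. Since $e$ is flat at $0$, we have $\norm{\chi(\cdot/\delta)e}_s\to0$ as $\delta\to0$. Hence, for small $\delta$, the map
\[
v\mapsto S\big(\chi(\cdot/\delta)e-\mathcal N(v)\big)
\]
is a contraction of a small closed ball in $H^{s+m-1}$. If $v$ is its fixed point, then $u_0+v\in C^k$ solves \eqref{main} in $B_r\cap B_\delta$. \qed

\section{The Holomorphic Case}\label{s3}

The aim of this section is to prove Theorem \ref{th:nec}. We divide the equation by a non-vanishing coefficient of $L$ and straighten the real part of the resulting vector field. We may then assume that $x_0=0$ and
\[
L=\p_t-ib(t,x)\cdot\p_x,\qquad(t,x)\in\R\times\R^{n-1},
\]
with $b$ real. Set $q(t,x,\xi)=b(t,x)\cdot\xi$ and $\nabla q=(\p_xq,\p_\xi q)=(\p_xq,b)$. In these coordinates, (P) holds in a product neighbourhood of $0$ if and only if $t\mapsto q(t,x,\xi)$ does not change sign there for any $(x,\xi)$, see \cite[Chapter IV]{BCH}. We assume that (P) fails in every neighbourhood of $0$.

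\subsection{Gaussian beam construction}
Fix an integer $M\ge2$. A \emph{beam} on an interval $I$ consists of a smooth real curve $y(t)$ and a phase $\varphi(t,x)=\Phi(t,x-y(t))$. Here
\[
\Phi(t,X)=w(t)+\eta(t)\cdot X+\tfrac12\Gamma(t)X\cdot X+\cdots
\]
is a polynomial in $X$ of degree at most $M$, with $\eta$ real and $\im\Gamma$ positive definite, and we require that
\begin{equation}\label{eikonal}
L\varphi=O(|x-y(t)|^{M+1}).
\end{equation}
If $\Pi_M$ denotes the Taylor polynomial of degree $M$ at $X=0$, then \eqref{eikonal} is equivalent to
\begin{equation}\label{ode}
\p_t\Phi=\Pi_M\big[(y'+ib(t,y+X))\cdot\p_X\Phi\big].
\end{equation}
The terms of degree $0$ and $1$ are $w'=(y'+ib)\cdot\eta$ and $\eta'=\Gamma(y'+ib)+i\p_xq$, where $b$ and $\p_xq$ are evaluated at $(t,y,\eta)$. The expression for $\eta'$ is real precisely when
\begin{equation}\label{centre}
y'=-(\im\Gamma)^{-1}v,\qquad v=\p_xq+(\re\Gamma)b,
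\end{equation}
and then $\eta'=(\re\Gamma)y'-(\im\Gamma)b$. Thus \eqref{ode}--\eqref{centre} is a smooth system of ordinary differential equations, and arbitrary initial data with $\eta$ real and $\im\Gamma>0$ give a beam for a short time. As long as $\Gamma$ and $(\im\Gamma)^{-1}$ are bounded, we have
\begin{equation}\label{drift}
|y'|+|\eta'|\le C|\nabla q(t,y,\eta)|.
\end{equation}
Furthermore, the function $\gamma(t)=q(t,y(t),\eta(t))$ satisfies
\begin{equation}\label{gamma}
\im w'=\gamma,\qquad\gamma'=\p_tq-(\im\Gamma)^{-1}v\cdot v-(\im\Gamma)b\cdot b.
\end{equation}

We need beams along which $\gamma$ changes sign. They must be arbitrarily short and have bounded speed, because the amplitudes will exist only for a short time.

\begin{lemma}\label{lem:beam}
Let $U$ be an open neighbourhood of $0$. There are a compact set $K\subset U$ and $C_0>0$ with the following property. For every $\delta>0$ there is a beam on an interval $[t_1,t_2]$ of length less than $\delta$ such that
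\[
(t,y(t))\in K,\qquad|y'(t)|\le C_0,\qquad\gamma(t_1)<0<\gamma(t_2).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Suppose that $q=0$ and $\p_tq\ne0$ at some point $(t_0,y_0,\eta_0)$ with $(t_0,y_0)\in U$. Replacing $\eta_0$ by $-\eta_0$ if necessary, we have $\p_tq>0$ there. We start a beam at this point. If $b(t_0,y_0)\ne0$, choose the symmetric matrix $\re\Gamma(t_0)$ so that $v=0$, and take $\im\Gamma(t_0)=\varepsilon\,\mathrm{Id}$. If $b(t_0,y_0)=0$, take $\Gamma(t_0)=i\varepsilon^{-1}\mathrm{Id}$. For small $\varepsilon>0$, \eqref{gamma} gives $\gamma(t_0)=0<\gamma'(t_0)$. The restrictions of this beam to short intervals around $t_0$ have the required properties.

\smallskip
\textbf{Step 2.} From now on we assume that
\begin{equation}\label{flat}
q=0\ \Longrightarrow\ \p_tq=0\quad\text{over }U.
\end{equation}
Consider the beams with initial data $\Phi(t_1,X)=\eta\cdot X+i|X|^2/2$, where $|t_1|\le\delta_0$, $|y(t_1)|\le r$ and $|\eta|\le2$. If $r$ and $\delta_0$ are small, all these beams exist for $|t|\le\delta_0$ and stay in a compact set $K\subset U$, with $\eta$, $\Gamma$ and $(\im\Gamma)^{-1}$ uniformly bounded. In particular $|y'|\le C_0$.

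Let $\delta\le\delta_0$ and $O=\{|t|<\delta/2,\ |x|<r,\ |\xi|<2\}$. Take all of the above beams that start at a point of $O\cap\{q<0\}$. Let $E_0$ be the set of points $(t,y(t),\eta(t))\in O$ that they reach at times $t\ge t_1$, and let $E$ be the closure of $E_0$ in $O$. If $q>0$ somewhere on $E_0$, we are done. Otherwise
\begin{equation}\label{sandwich}
O\cap\{q<0\}\subset E\subset\{q\le0\},
\end{equation}
and we shall derive a contradiction.

Let $e=(1,0,0)$ be the unit vector in the direction of $t$. We claim that
\begin{equation}\label{tangent}
\dist(\rho+\tau e,E)=o(\tau)\quad\text{as }\tau\downarrow0,\qquad\rho\in E.
\end{equation}
This is clear if $q(\rho)<0$. If $q(\rho)=0$ and $\nabla q(\rho)\ne0$, then $q(\rho+\tau e)=O(\tau^2)$ by \eqref{flat}. A displacement of size $O(\tau^2)$ in the direction $-\nabla q(\rho)$ then leads to a point of $O$ where $q<0$, and this point is in $E$. Finally, let $\nabla q(\rho)=0$. Choose $\rho_\nu\in E_0$ tending to $\rho$, and follow the beam through $\rho_\nu$ for a further time $\tau$. We have $|\nabla q|\le C\dist(\cdot,\rho)$. By \eqref{drift} and Gronwall's inequality, the endpoint is within $C(|\rho_\nu-\rho|+\tau^2)$ of $\rho+\tau e$. It belongs to $E_0$ when $\tau$ is small and $\nu$ is large. Letting $\nu\to\infty$ proves \eqref{tangent}.

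\smallskip
\textbf{Step 3.} Let $\rho\in E$ and $d(s)=\dist(\rho+se,E)$. For small $s\ge0$ the distance is attained at a point of $E$, and \eqref{tangent} at that point gives $d(s+\tau)\le d(s)+o(\tau)$. Since $d$ is continuous and $d(0)=0$, we get $d(s)=0$ for small $s\geq0$. As $E$ is closed in $O$, it follows that $\rho+se\in E$ whenever $s\ge0$ and $\rho+se\in O$. By \eqref{sandwich}, $q$ cannot pass from negative to positive values along a $t$-line in $O$. Since $q$ is linear in $\xi$, it cannot change sign along such a line at all. This contradicts the failure of (P).
\end{proof}

\subsection{Amplitudes depending on the unknown}
Fix $f_0\in C^\infty$ and $R>0$. For functions $Z(t,x,\zeta)$ that are holomorphic in $\zeta\in\C$, define
\[
\mathcal LZ=LZ+(\dv L)Z+\big(f_0(t,x)-F(t,x,\zeta)\big)\p_\zeta Z,\qquad\dv L=-i\,\p_x\cdot b.
\]

\begin{lemma}\label{lem:amp}
Let $K$ and $C_0$ be as in Lemma \ref{lem:beam}. There is $\delta>0$ such that, for each beam given by that lemma and each $t_*\in[t_1,t_2]$, we can find
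\[
a(t,x,\zeta)=\sum_{|\alpha|\le M}a_\alpha(t,\zeta)(x-y(t))^\alpha,
\]
which is $C^1$ in $t\in[t_1,t_2]$, holomorphic for $|\zeta|<R+1$, and satisfies
\[
a(t_*,x,\zeta)=\zeta,\qquad\mathcal La=O(|x-y(t)|^{M+1})\quad\text{uniformly for }|\zeta|\le R.
\]
\end{lemma}

\begin{proof}
The vanishing of the Taylor coefficients of $\mathcal La$ of degree at most $M$ is a linear system
\[
\p_t\mathbf a=A_0(t)\mathbf a+A_1(t,\zeta)\p_\zeta\mathbf a,\qquad\mathbf a=(a_\alpha).
\]
The matrices are smooth in $t$ and holomorphic in $\zeta$. For $|\zeta|\le R+2$ they have a bound that depends on the beam only through $M$, $K$ and $C_0$. We solve the system by its Picard series, starting at $t_*$. Applying Cauchy's estimate $\nu$ times, on discs whose radii decrease by $1/\nu$, we see that the $\nu$th term is at most $C(C\nu)^\nu|t-t_*|^\nu/\nu!$ for $|\zeta|\le R+1$. The series therefore converges if $Ce\delta<1$.
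\end{proof}

\begin{lemma}\label{lem:identity}
Let $u$ be a weak solution of $Lu+F(t,x,u)=f$ in $U$ with $|u|\le R$. Let $Z$ be $C^1$, holomorphic for $|\zeta|<R+1$, and zero for $(t,x)$ outside a compact subset of $U$. Then
\[
\int(f-f_0)\,(\p_\zeta Z)(t,x,u)\,dt\,dx=-\int(\mathcal LZ)(t,x,u)\,dt\,dx.
\]
\end{lemma}

\begin{proof}
Let $u_\varepsilon$ be the usual mollifications of $u$, so that $|u_\varepsilon|\le R$. The integral of $(L+\dv L)[Z(t,x,u_\varepsilon)]$ is zero. Since $Z$ is holomorphic in $\zeta$, the chain rule gives
\[
\int\big(LZ+(\dv L)Z\big)(t,x,u_\varepsilon)+(\p_\zeta Z)(t,x,u_\varepsilon)\,Lu_\varepsilon\,dt\,dx=0.
\]
Now $u_\varepsilon\to u$ almost everywhere, and $Lu_\varepsilon\to Lu=f-F(t,x,u)$ in $L^2_{\rm loc}$ by Friedrichs' lemma. We let $\varepsilon\to0$.
\end{proof}

\subsection{Proofs of Theorems \ref{th:nec} and \ref{th:first}}

\begin{proof}[Proof of Theorem \ref{th:nec}]
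Let $U$ be a small ball centred at $0$ and let $R>0$. Denote by $\mathcal F$ the set of smooth $f$ for which there is a weak solution in $U$ with $|u|\le R$. Countably many pairs $(U,R)$ suffice, so it is enough to show that $\mathcal F$ is nowhere dense. Fix $f_0\in C^\infty$ and an integer $N\ge0$. We shall find $g_\lambda\in C_c^\infty(U)$, tending to $0$ in $C^N$, such that $f_0+g_\lambda$ is not in the closure of $\mathcal F$.

Set $M=2N+2n+5$. Take $\delta$ from Lemma \ref{lem:amp} and a corresponding beam from Lemma \ref{lem:beam}. By \eqref{gamma}, $\im w$ attains its minimum at some $t_*\in(t_1,t_2)$ and is strictly larger at both endpoints. We subtract a constant from $\varphi$ so that $w(t_*)=0$. In a thin tube around the curve,
\[
\im\varphi\ge\im w(t)+c|x-y(t)|^2,\qquad\im w\ge0,
\]
with $c>0$. Hence there is $\chi\in C_c^\infty(U)$, supported in this tube and equal to $1$ near $z_*=(t_*,y(t_*))$, such that $\im\varphi$ has a positive lower bound on $\supp d\chi$. Take $a$ from Lemma \ref{lem:amp} and put $Z=\chi e^{i\lambda\varphi}a$. By \eqref{eikonal},
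\[
|\mathcal LZ|\le C\lambda|x-y(t)|^{M+1}e^{-c\lambda|x-y(t)|^2}+Ce^{-c'\lambda}\le C\lambda^{(1-M)/2}=C\lambda^{-N-n-2}
\]
for $\lambda\ge1$ and $|\zeta|\le R$. Also, $\p_\zeta Z$ is bounded uniformly in $\lambda$.

Write $z=(t,x)$. Choose $\psi\in C_c^\infty(\R^n)$ with $\int\psi(Y)e^{i\,d\varphi(z_*)Y}dY=1$, and set
\[
g_\lambda(z)=\lambda^{-N-1}\psi(\lambda(z-z_*)).
\]
Then $g_\lambda\to0$ in $C^N$. On $\supp g_\lambda$ we have $\p_\zeta a=1+O(\lambda^{-1})$ for all $|\zeta|\le R$. Therefore
\[
\int g_\lambda(z)\,(\p_\zeta Z)(z,u(z))\,dz=\lambda^{-N-n-1}(1+o(1)),
\]
uniformly over all measurable $u$ with $|u|\le R$. Suppose that $f\in\mathcal F$ and $|f-f_0-g_\lambda|\le\lambda^{-N-n-2}$ on $\supp\chi$. Then Lemma \ref{lem:identity} gives
\[
\lambda^{-N-n-1}(1+o(1))=O(\lambda^{-N-n-2}),
\]
with bounds independent of $f$. This is impossible for large $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:first}]
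If $F$ is not holomorphic, Theorem \ref{th:suff} applies. If $F$ is holomorphic and (P) fails in every neighbourhood of $x_0$, then Theorem \ref{th:nec} and Baire's theorem give an $f$ with no local solution.

It remains to consider the known case \cite{Deh,HS}, where $F$ is holomorphic and (P) holds. The linearization $T=L+F'(u_0)$ is then a linear differential operator of principal type satisfying (P). By \cite{BF}, such an operator has, for each $s\ge0$, a bounded right inverse $H^s\to H^{s+m-1}$ on some neighbourhood of $x_0$. This is the conclusion of Proposition \ref{prop:inverse}, and the argument of Section \ref{s2.2} applies without change.
\end{proof}

\section{A Second Order Equation}\label{s4}

In this section $P$ is the operator \eqref{model}. If $F$ is affine, the equation is linear and violates \eqref{bracket} at the origin. By \cite{Ho60}, there is then a smooth $f$ for which it has no solution near the origin. We assume from now on that $F$ is not affine.

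Choose $z_0$ with $F''(z_0)\ne0$. We substitute $z_0+\kappa u$ for $u$, where $\kappa=2/F''(z_0)$, divide by $\kappa$, and absorb a constant into $f$. This reduces the problem to
\[
F(u)=au+u^2+G(u),\qquad a\in\C,\quad G\text{ entire},\quad G(u)=O(u^3).
\]
After cutting off $f$, we may assume that $(x,y)\in\T^2=(\R/2\pi\Z)^2$. For $k=(\xi,\eta)\in\Z^2$ we write $e_k=e^{i(\xi x+\eta y)}$ and $u=\sum_ku_k(t)e_k$. Then $(Pu)_0=0$, and for $k\neq0$
\begin{equation}\label{modes}
(Pu)_k=i(\xi+i\eta)\big(u_k'-t\mu_ku_k\big),\qquad\mu_k=\frac{\xi^2}{\xi+i\eta}.
\end{equation}
Fix $\theta\in C^\infty(\T^2)$ that has mean value $1$ and vanishes near the origin. It suffices to solve
\begin{equation}\label{periodic}
Pu+F(u)=f+c(t)\theta\quad\text{on }I\times\T^2,\qquad I=[-T,T],
\end{equation}
for some $0<T\le1/2$ and some function $c$.

We first explain the role of the non-linearity. When $\re\mu_k$ is large and positive, the equation \eqref{modes} can be solved with good bounds only if its right-hand side satisfies one moment condition. We shall enforce this condition by writing $e_k$ as the product of $e^{i\Lambda^2y}$ and $e^{i(\xi x+(\eta-\Lambda^2)y)}$, with $\Lambda$ comparable to $\xi^2$. The first wave is annihilated by $P$. The second has $|\mu|\le1$, so it is not subject to a moment condition. The amplitudes of both families must decay faster than any power of the frequency, and we arrange this with weights adapted to $f$.

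In what follows, constants may depend on $f$, $F$ and $\theta$, but not on $T$ or on the parameter $\varepsilon$ introduced below.

\subsection{Function spaces}
The space $W^{1,1}(I)$ is a Banach algebra with the norm $|v|_I=\sup_I|v|+\int_I|v'|$. Set
\[
[k]=|\xi|+|\eta|^{1/2},\qquad\jap k=1+[k],\qquad\rho(k)=\max(|\eta|^{1/2}-|\xi|,0).
\]
Then $[k+l]\le[k]+[l]$ and $|\rho(k+l)-\rho(k)|\le[l]$. Define
\[
\omega(r)=\sum_{\nu\ge1}\log\Big(1+\frac{\sqrt r}{R_\nu}\Big),\qquad h(r)=\tfrac13\omega(r^{1/3}),
\]
where the numbers $R_\nu\ge2^\nu$ grow so fast that
\begin{equation}\label{adapt}
\sum_k\big(|f_k|_{[-1,1]}+|\theta_k|\big)\jap ke^{2\omega([k])}<\infty.
\end{equation}
Such a choice is possible because the Fourier coefficients decay rapidly. Indeed, by dominated convergence we can choose the $R_\nu$ successively so that the $\nu$th term of $\omega$ increases the sum by at most $2^{-\nu}$.

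The functions $\omega$ and $h$ are increasing, concave and zero at $0$, hence subadditive. Moreover
\begin{equation}\label{omega}
\omega(2r)\le\tfrac32\omega(r),\qquad h(r)\le r^{1/6},\qquad\frac{\omega(r)}{\log r},\ \frac{h(r)}{\log r}\to\infty\quad\text{as }r\to\infty.
\end{equation}
We use the weights
\[
W_X(k)=e^{\omega(|\xi|)+h([k])},\qquad W_Y(k)=\frac{e^{2\omega(|\xi|)-h(\rho(k))}}{1+\rho(k)},
\]
and the norms
\[
\norm u_X=\sup_{R>0}R\sum_{\jap k\ge R}W_X(k)|u_k|_I,\qquad\norm u_Y=\sum_kW_Y(k)|u_k|_I,\qquad\norm u=\norm u_X+\norm u_Y.
\]
Note that $\sum_kW_X(k)|u_k|_I\le\norm u_X\le\sum_k\jap kW_X(k)|u_k|_I$. Let $\mathcal A$ be the Banach space defined by $\norm\cdot$, and let $\mathcal A_0$ be the subspace where $u_0=0$. By \eqref{adapt}, $\norm f$ and $\norm\theta$ are bounded independently of $T$.

\begin{lemma}\label{lem:product}
We have
\[
\norm{uv}_X\le4\norm u_X\norm v_X,\qquad\norm{uv}_Y\le4\big(\norm u_Y\norm v_X+\norm u_X\norm v_Y\big).
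\]
\end{lemma}

\begin{proof}
We have $W_X(k+l)\le W_X(k)W_X(l)$. If $\jap{k+l}\ge R$, then $\jap k\ge R/2$ or $\jap l\ge R/2$. This proves the first inequality.

For the second, it suffices by symmetry to consider the pairs $k=(\xi,\eta)$, $l=(\xi',\eta')$ with $|\xi'|\le|\xi|$. By concavity and \eqref{omega},
\[
\omega(|\xi+\xi'|)\le\omega(|\xi|)+\omega(2|\xi'|)-\omega(|\xi'|)\le\omega(|\xi|)+\tfrac12\omega(|\xi'|).
\]
Since also $h(\rho(k))\le h(\rho(k+l))+h([l])$, we obtain
\[
W_Y(k+l)\le W_Y(k)W_X(l)\,\frac{1+\rho(k)}{1+\rho(k+l)}.
\]
The quotient is at most $2$ if $\jap l<(1+\rho(k))/2$, and it is always at most $1+\rho(k)$. Multiply by $|v_l|_I$ and sum over $l$. Each of the two ranges of $l$ contributes at most $2W_Y(k)\norm v_X$. Multiplying by $|u_k|_I$ and summing over $k$ gives $4\norm u_Y\norm v_X$.
\end{proof}

It follows by induction that $\norm{u^\nu}_X\le4^{\nu-1}\norm u_X^\nu$ and $\norm{u^\nu}_Y\le\nu4^{\nu-1}\norm u_X^{\nu-1}\norm u_Y$. Hence $G$ acts analytically on $\mathcal A$, and
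\begin{equation}\label{Gprime}
\norm{G'(u)}_X\le C\norm u_X^2,\qquad\norm{G'(u)}\le C\norm u_X\norm u\qquad\text{if }\norm u_X\le1.
\end{equation}

\subsection{The interacting waves}
For $0<\varepsilon\le1$ define
\[
g=\sum_{j\ge0}A_je^{i\Lambda_j^2y},\qquad\Lambda_j=4^{j+2},\qquad A_j=\varepsilon\Lambda_j^{-1}e^{-h(\Lambda_j)}.
\]
Then $Pg=0$. Summing a geometric series, we get $\norm g\le C\varepsilon$.

\begin{lemma}\label{lem:linear}
There are linear maps $r\mapsto s$ and $r\mapsto v$ from $\mathcal A_0$ to $\mathcal A_0$ such that
\begin{equation}\label{linear}
P(s+v)+as+2gs=r
\end{equation}
and
\[
\norm s\le C\varepsilon^{-1}\norm r,\qquad\norm s_X+\norm v\le\delta(T)\varepsilon^{-1}\norm r.
\]
Here $\delta(T)$ is independent of $\varepsilon$ and tends to $0$ as $T\to0$.
\end{lemma}

\begin{proof}
Let $\mathcal C=\{k\ne0:T^2\re\mu_k\ge16\}$. Since $\re\mu_k=\xi^3/(\xi^2+\eta^2)$, we have
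\begin{equation}\label{cone}
\xi\ge16T^{-2}\ge64,\qquad|\eta|\le\xi^2,\qquad W_Y(k)=e^{2\omega(\xi)}\qquad\text{for }k\in\mathcal C.
\end{equation}

\smallskip
\textbf{Step 1.} We study the equations \eqref{modes}. Let $E(z)=\int_0^ze^{-\zeta^2/2}d\zeta$. For $z\neq0$ with $|\arg z|\le\pi/4$,
\[
\big|E(z)-\sqrt{\pi/2}\big|=\Big|e^{-z^2/2}\int_0^\infty e^{-z\tau-\tau^2/2}d\tau\Big|\le\frac1{\re z}.
\]
So $E$ is bounded in this sector, and $|E(z)|\ge1$ if $\re z\ge4$. For $k\in\mathcal C$ we have $\re(T\sqrt{\mu_k})\ge4$, and we may define the moment
\[
m_k(\phi)=\int_Ie^{-\mu_kt^2/2}\phi(t)\,dt\Big/\int_Ie^{-\mu_kt^2/2}\,dt.
\]
The exponential has the odd primitive $E(t\sqrt{\mu_k})/\sqrt{\mu_k}$. An integration by parts therefore gives
\begin{equation}\label{moment}
|m_k(\phi)|\le C|\phi|_I.
\end{equation}

Let $k\ne0$, and assume that $m_k(\phi)=0$ if $k\in\mathcal C$. The equation $i(\xi+i\eta)(\psi'-t\mu_k\psi)=\phi$ has the solution
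\[
\psi(t)=K_k\phi(t)=\frac1{i(\xi+i\eta)}\int_{t_0}^te^{\mu_k(t^2-\tau^2)/2}\phi(\tau)\,d\tau.
\]
For $k\notin\mathcal C$ we take $t_0=0$, and the exponential has modulus at most $e^8$. For $k\in\mathcal C$, the choices $t_0=-T$ and $t_0=T$ give the same function, because $m_k(\phi)=0$. We use the first for $t\le0$ and the second for $t\ge0$, and the exponential then has modulus at most $1$. Estimating $\psi'$ from the equation, we obtain in both cases
\begin{equation}\label{K}
|K_k\phi|_I\le CT\,\frac{1+|\mu_k|}{|\xi+i\eta|}\sup_I|\phi|\le2CT\sup_I|\phi|.
\end{equation}

\smallskip
\textbf{Step 2.} We construct $s$. For $k\in\mathcal C$, define $j=j(k)$ by $2^j\le\xi<2^{j+1}$, and set $k'=(\xi,\eta-\Lambda_j^2)$. The map $k\mapsto k'$ is injective. We have $4\xi^2\le\Lambda_j\le16\xi^2$, and hence by \eqref{cone}
\begin{equation}\label{shift}
\rho(k')\ge\Lambda_j-2\xi\ge\Lambda_j/2,\qquad\jap{k'}\le2\Lambda_j\le\xi^3,\qquad|\mu_{k'}|\le1.
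\end{equation}
Define the function, independent of $t$,
\[
s=\sum_{k\in\mathcal C}\frac{m_k(r_k)}{2A_{j(k)}}\,e_{k'}.
\]
By concavity, \eqref{omega} and \eqref{shift},
\[
h(\Lambda_j)-h(\rho(k'))\le2\xi\,\frac{h(\Lambda_j/2)}{\Lambda_j/2}\le\Lambda_j^{1/2}(\Lambda_j/2)^{-5/6}\le1.
\]
Thus $W_Y(k')/A_j\le C\varepsilon^{-1}W_Y(k)$. Next, \eqref{shift} gives $h(2\Lambda_j)\le\omega(\xi)/3$, so that
\[
\frac{\jap{k'}W_X(k')}{A_j}\le2\varepsilon^{-1}\Lambda_j^2\,e^{\omega(\xi)+2h(2\Lambda_j)}\le C\varepsilon^{-1}\xi^4e^{-\omega(\xi)/3}\,W_Y(k).
\]
Together with \eqref{moment} and \eqref{cone}, these bounds yield
\[
\norm s_Y\le C\varepsilon^{-1}\norm r,\qquad\norm s_X\le C\varepsilon^{-1}\norm r\sup_{\xi\ge16T^{-2}}\xi^4e^{-\omega(\xi)/3}.
\]
By \eqref{omega}, the supremum is bounded and tends to $0$ as $T\to0$.

\smallskip
\textbf{Step 3.} We construct $v$. Let $k\in\mathcal C$ and $j=j(k)$. The second coordinate of $k'$ has modulus greater than $\xi^2$. The same holds for $k'+(0,\Lambda_\ell^2)$ when $\ell\ne j$, since $|\Lambda_\ell^2-\Lambda_j^2|\ge\frac{15}{16}\Lambda_j^2$. By \eqref{cone}, none of these frequencies belongs to $\mathcal C$. Consequently, the coefficients of
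\[
\phi=r-2gs-as-Ps
\]
satisfy $\phi_k=r_k-m_k(r_k)$, and hence $m_k(\phi_k)=0$, for every $k\in\mathcal C$. Also $\phi_0=0$, because all frequencies of $s$ and $gs$ have $\xi\neq0$. We may therefore set $v=\sum_{k\ne0}(K_k\phi_k)e_k$, and \eqref{linear} holds.

We have $(Ps)_{k'}=-it\xi^2s_{k'}$. By the first inequality in \eqref{K} and by \eqref{shift}, this term contributes at most
\[
CT(1+|\mu_{k'}|)|\mu_{k'}||s_{k'}|\le2CT|s_{k'}|
\]
to $|v_{k'}|_I$. For the other terms we use the second inequality in \eqref{K}, together with \eqref{moment}. With Lemma \ref{lem:product} we arrive at
\[
\norm v\le CT\big(\norm r+\norm{gs}+\norm s\big)\le CT\varepsilon^{-1}\norm r.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{th:second}}
Given $\varepsilon$, we choose $T$ so small that $\delta(T)\le\varepsilon^3$. For $r\in\mathcal A_0$, take $s$ and $v$ from Lemma \ref{lem:linear} and put $w=s+v$. Then
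\begin{equation}\label{wbounds}
\norm v+\norm w_X\le2\varepsilon^2\norm r,\qquad\norm w\le C\varepsilon^{-1}\norm r.
\end{equation}
By \eqref{linear} and $Pg=0$, the function $u=g+w$ satisfies $Pu+F(u)=r+\mathcal N(r)$, where
\[
\mathcal N(r)=a(g+v)+g^2+2gv+w^2+G(g+w).
\]
Define $\Pi\phi=\phi-\phi_0\theta$. This maps $\mathcal A$ to $\mathcal A_0$, with norm bounded independently of $T$. We shall solve
\begin{equation}\label{fixed}
r=\Pi\big(f-\mathcal N(r)\big)
\end{equation}
in the ball $\norm r\le R$ of $\mathcal A_0$, where $R\ge\norm{\Pi f}+1$ is independent of $T$ and $\varepsilon$.

In this ball we have $\norm u_X\le C\varepsilon$ and $\norm u\le C\varepsilon^{-1}$. For small $\varepsilon$, \eqref{Gprime} therefore gives $\norm{G'(u)}_X\le C\varepsilon^2$ and $\norm{G'(u)}\le C$. If $\dot v$ and $\dot w$ correspond to $\dot r\in\mathcal A_0$, then
\[
\mathcal N'(r)\dot r=a\dot v+2g\dot v+2w\dot w+G'(u)\dot w.
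\]
Lemma \ref{lem:product} implies that $\norm{\phi\psi}\le4(\norm\phi_X\norm\psi+\norm\phi\norm\psi_X)$. Applying this to each product and using \eqref{wbounds}, we find
\[
\norm{\mathcal N'(r)\dot r}\le C\big(\varepsilon^2+\varepsilon^2\varepsilon^{-1}\big)\norm{\dot r}\le C\varepsilon\norm{\dot r}.
\]
Also $\norm{\mathcal N(0)}=\norm{F(g)}\le C\varepsilon$. For small $\varepsilon$, the right-hand side of \eqref{fixed} is thus a contraction of the ball into itself. Its fixed point gives a solution $u\in\mathcal A_0$ of \eqref{periodic}. Taking mean values over $\T^2$ shows that $c=(F(u)-f)_0$.

It remains to check that $u$ is smooth. By \eqref{omega}, $W_X(k)$ grows faster than any power of $\jap k$, so $u\in C(I;C^\infty(\T^2))$. We have $u_0=0$, and for $k\ne0$ equations \eqref{modes} and \eqref{periodic} give
\[
u_k'=t\mu_ku_k+\frac{\big(\Pi(f-F(u))\big)_k}{i(\xi+i\eta)}.
\]
Since $|\mu_k|\le|\xi|$, it follows by induction that $u\in C^\nu(I;C^\infty(\T^2))$ for every $\nu$. As $\theta$ vanishes near the origin, $u$ is a smooth solution of $Pu+F(u)=f$ there. \qed

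\end{document}
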